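# Existence of canonical differential equations for Feynman integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Henn conjectured that Feynman integrals of polylogarithmic type satisfy differential equations in a canonical d-log form. We prove that an integral family has such a form if and only if all solutions of its differential equations are polylogarithmic, for any number of loops and kinematic variables. The change of basis is algebraic, the constant matrices are rational, and the condition can be tested at a finite order in the regulator $\epsilon$. For arbitrary families, including elliptic and Calabi–Yau ones, we prove that an $\epsilon$-factorized form exists, and that near any given singular point it can be chosen with logarithmic poles only. We also give a terminating algorithm for the rational part of the $\epsilon$-factorization.

## 1 Introduction

Differential equations are the main tool for evaluating multi-loop Feynman integrals. In $D=D_0-2\epsilon$ dimensions, with $D_0$ an integer, a basis $\vec I$ of $N$ integrals satisfies
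$$d\vec I=A(x,\epsilon)\,\vec I, \tag{1.1}$$
where $A$ is a matrix of one-forms, rational in $\epsilon$ and in the kinematic variables $x$. Henn proposed [1, 2] that in the polylogarithmic case a change of basis $\vec I=T\vec g$ leads to the canonical form
$$d\vec g=\epsilon\Big[\sum_k A_k\,d\log\alpha_k(x)\Big]\vec g, \tag{1.2}$$
with constant matrices $A_k$ and algebraic letters $\alpha_k$. The lecture notes [2] describe two ways of searching for $T$, one algebraic and one based on d-log integrands [3]. They do not show that the search must succeed, and they list spurious singularities, algebraic functions and several variables among the open problems.

Much has been learned since. For one variable and rational $T$, the algorithm of Lee [4] and the criterion of Lee and Pomeransky [5] decide whether a given system can be reduced. An ansatz method for several variables was given in [6]. Beyond polylogarithms, $\epsilon$-factorized equations have been constructed with transcendental $T$, see e.g. [7, 8]. The most general result is due to the $\epsilon$-collaboration [9]. They prove that a system can be $\epsilon$-factorized once it has a certain Laurent form compatible with a filtration. That such a form can be reached is an observation, for which they have no proof. To our knowledge, no general existence theorem is available, either for (1.2) or for $\epsilon$-factorization.

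In this paper we prove three such theorems.

- Every integral family can be brought to the Laurent form of [9] by a rational transformation, which a terminating algorithm computes from (1.1). Every family can therefore be $\epsilon$-factorized (Theorem 1).
- Near any given singular point, the $\epsilon$-factorized equations can be chosen to have logarithmic poles only (Theorem 2).
- The canonical form (1.2) exists if and only if the solutions of (1.1) are polylogarithmic (Theorem 3). This is our main result.

Several ingredients come from earlier work. The description of Feynman integrals by twisted cohomology is that of [10]. Dimensional regularization was related to the logarithm motive by Marcolli [11], and motivic $\epsilon$-expansions of Lauricella functions were constructed by Brown and Dupont [12]. Hodge theory guides the choice of basis in [8, 9], and the point $\epsilon=\infty$ was exploited in [13]. Our use of a filtration opposite to the Hodge filtration is adapted from M. Saito's solution of the Birkhoff problem in singularity theory [14].

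The paper is organized as follows. In section 2 we define the systems under study and control their dependence on $\epsilon$. Section 3 contains the algebraic part of the argument. In section 4 we construct bases from Hodge theory, and in section 5 we apply the construction to polylogarithmic families.

## 2 Integral families and their basic properties

### 2.1 Definitions

Let $S$ be a smooth connected complex variety, the kinematic space, and let $K=\mathbb C(S)$. We remove hypersurfaces from $S$ when convenient. Let $X\to S$ be a smooth affine family of relative dimension $n$, and let $f$ be a nowhere vanishing function on $X$. The twisted cohomology
$$H(X,f)=H^n\big(\Omega^\bullet(X_K)\otimes K(\epsilon),\ d+\epsilon\,d\log f\wedge\big)$$
consists of integrands $f^\epsilon\omega$ modulo total derivatives. Differentiation under the integral sign defines the Gauss–Manin connection $\nabla$. In a basis, $\nabla$ is given by (1.1).

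We also allow symmetry relations. Let $(X',f')$ be another such pair, and let $\sigma_a:X\to X'$ be morphisms over $S$ with $f=f'\circ\sigma_a$. A relation is the image of a map $\sum_a c_a\sigma_a^*$ with $c_a\in\mathbb Q$. We call the quotient $M$ of $H(X,f)$ by finitely many relations a **geometric system**, and write $N=\dim M$.

### 2.2 Integration-by-parts identities

Consider $\ell$ loop momenta $k_i$ and $E$ independent external momenta $p_a$, with Gram determinant $G\ne0$. Let $k_i^\perp$ be the part of $k_i$ orthogonal to the $p_a$, and set
$$u_{ia}=k_i\cdot p_a,\qquad \lambda_{ij}=k_i^\perp\cdot k_j^\perp,\qquad \Delta=\det\lambda .$$
Scalar integrands form the ring $R=K(\epsilon)[u,\lambda,z_1^{-1},\dots,z_\nu^{-1}]$, where the $z_j$ are the inverse propagators. The integration-by-parts (IBP) identities set $\partial_{k_i}\cdot(q\,h)$ to zero, for $h\in R$ and $q\in\{k_j,p_a\}$.

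Up to a constant, the Baikov measure [15] is
$$\varpi=G^{-\ell/2}\Delta^{(D-E-\ell-1)/2}\,du\,d\lambda=y\,f^\epsilon\,du\,d\lambda,\qquad f=\frac1\Delta,\qquad y^2=G^{-\ell}\Delta^{D_0-E-\ell-1}.$$
Let $X$ be the double cover of $\{z_1\cdots z_\nu\Delta\neq0\}$ with coordinate $y$. The following identification is commonly used, and we include a proof.

**Lemma 1.** *The map $h\mapsto h\varpi$ identifies $R$ modulo IBP identities with the part of $H(X,f)$ that is odd in $y$, compatibly with kinematic derivatives.*

*Proof.* Put $\partial_{li}=(1+\delta_{li})\,\partial/\partial\lambda_{li}$ and $\theta_{ji}=\sum_l\lambda_{jl}\partial_{li}$. Take for $q$ the basis dual to the $p_a$, and the vectors $k_j^\perp$. The IBP relations are then the images of the operators
$$\partial/\partial u_{ia},\qquad \theta_{ji}+(D-E)\delta_{ij}. \tag{2.1}$$
Let $\mathcal D$ be the Weyl algebra in $u,\lambda$ over $K(\epsilon)$, and let $\mathcal N$ be its quotient by the right ideal generated by (2.1). Then $R$ modulo IBP equals $\mathcal N\otimes_{\mathcal D}R$.

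Right multiplication by $\theta_{ji}$ on $\mathcal N$ is induced by $O\mapsto[O,\theta_{ji}]-(D-E)\delta_{ij}O$. This map preserves the finite-dimensional space of operators $O$ of any bounded total degree.

By Turnbull's version of the Capelli identity [16], $\Delta\det\partial$ is a polynomial of degree $\ell$ in the $\theta_{ji}$ with leading part $\det\theta$. The same holds for $(\det\partial)\Delta$, since $\theta_{ji}\Delta=\Delta(\theta_{ji}+2\delta_{ij})$. On each of the finite-dimensional spaces, both products therefore act as matrix polynomials in $D$ with leading term $(-D)^\ell\,\mathbb 1$, which are invertible over $K(\epsilon)$. Hence both act bijectively on $\mathcal N$, and so does $\Delta$. We may thus replace $R$ by $R[1/\Delta]$ without changing the quotient.

Applying (2.1) to $h$ and multiplying by $\varpi$ gives the Lie derivative of $h\varpi$ along $\partial/\partial u_{ia}$ or $\theta_{ji}$. These vector fields span all vector fields where $\Delta\ne0$, so the relations are exactly the total derivatives. Finally, kinematic derivatives are combinations of mass derivatives and of the operators $p_a\cdot\partial_{p_b}$. These leave $\varpi$ invariant, so they act on $h\varpi$ as Lie derivatives, which is the action of $\nabla$. ∎

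The odd part is the quotient by the image of $1+\sigma^*$, where $\sigma$ changes the sign of $y$. Graph symmetries are also relations in the sense of section 2.1, with $X'$ the space belonging to a sector. Integral families are therefore geometric systems, with or without their symmetries, and with $n=\ell E+\ell(\ell+1)/2$.

### 2.3 Behavior at finite and at large $\epsilon$

By resolution of singularities, after shrinking $S$ there is a smooth projective family $\bar X\supset X$ whose boundary $Y$ is a relative simple normal crossing divisor. We choose it so that the $\sigma_a$ extend. Consider the complex of logarithmic forms
$$C=\big(\Omega^\bullet_{\bar X_K}(\log Y)[\epsilon],\ d+\epsilon\,d\log f\wedge\big).$$
Let $\mathcal F^p\subset C[\epsilon^{-1}]$ be the subcomplex spanned by the terms
$$\epsilon^k\omega,\qquad k\le\deg\omega-p. \tag{2.2}$$
We write $P$ for the hypercohomology $\mathbb H^n(C)$ modulo the relations, and $L$ for its image in $M$. Let $\mathcal O_\infty\subset K(\epsilon)$ be the ring of functions regular at $\epsilon=\infty$, and let $L_\infty\subset M$ be the $\mathcal O_\infty$-span of the image of $\mathbb H^n(\mathcal F^0)$.

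**Lemma 2.** *$L$ and $L_\infty$ are free of rank $N$ over $K[\epsilon]$ and $\mathcal O_\infty$ respectively, and $L=P/\text{torsion}$. They satisfy*
$$\nabla L\subset L\otimes\Omega^1_K,\qquad \nabla L_\infty\subset\epsilon L_\infty\otimes\Omega^1_K. \tag{2.3}$$
*Any $\epsilon$-independent integrand lies in $q(\epsilon)^{-1}L$ for some nonzero $q\in\mathbb Z[\epsilon]$.*

*Proof.* The groups $H^j(\bar X_K,\Omega^i(\log Y))$ are finite-dimensional. Hence the hypercohomology of $C$ is finitely generated over $K[\epsilon]$, and that of $\mathcal F^0$ over $K[1/\epsilon]$.

We compare with forms having higher poles as in [17]. Let $t=0$ be a component of $Y$ along which $f$ has order $a$. Consider the complex with $b+1$ extra powers of $1/t$, modulo the complex with $b\ge0$ extra powers. On this quotient, contraction with $t\partial_t$ is a local homotopy between zero and multiplication by $a\epsilon-b-1$. Inverting these polynomials therefore removes all higher poles. This gives $P\otimes K(\epsilon)=M$, the statements on ranks, and the last claim.

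The connection is the connecting map of the sequence
$$0\to\Omega^1_K\otimes C[-1]\to C_{\rm abs}\to C\to0,$$
where $C_{\rm abs}$ contains forms with at most one kinematic differential [18]. The sequence is defined over $K[\epsilon]$, which gives the first inclusion in (2.3). If we impose (2.2) on $C_{\rm abs}[\epsilon^{-1}]$, the quotient is $\mathcal F^p$ and the subcomplex is $\Omega^1_K\otimes\mathcal F^{p-1}[-1]$. So $\nabla$ lowers $p$ by at most one. Since $\mathcal F^{-1}=\epsilon\mathcal F^0$, the second inclusion follows. ∎

In summary, there is one basis in which $A$ is polynomial in $\epsilon$, and another in which $A$ grows at most linearly at large $\epsilon$.

## 3 Algebraic simplification of the dependence on $\epsilon$

### 3.1 Reaching an $\epsilon$-factorized form

Property (2.3) passes to $\nabla$-stable subspaces, by intersection, and to their quotients. The result of this section therefore remains true when any further linear relations among the integrals are imposed.

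**Theorem 1.** *Let $M$ be a geometric system, or a subquotient of one.*

*(i) There are a basis, obtained by a transformation rational in $x$ and $\epsilon$, and integers $\mu_i$, such that*
$$A_{ij}(x,\epsilon)=\sum_{k=\mu_j-\mu_i}^{1}\epsilon^kA^{(k)}_{ij}(x). \tag{3.1}$$
*Such a basis can be computed in finitely many steps from the matrix (1.1) in any basis of $\epsilon$-independent integrands.*

*(ii) Near any point where the $A^{(k)}$ are regular, a further transformation, polynomial in $1/\epsilon$ and holomorphic in $x$, gives $d\vec g=\epsilon B(x)\vec g$.*

Equation (3.1) is the filtration-compatible form of [9], here for the full system. The step from (i) to (ii) was proved there, and we give a short alternative proof.

*Proof of (i).* Write $\nabla_a$ for the derivative in $x_a$. The algorithm has three steps, of which the first two are saturations in the manner of [19].

**Step 1.** Start with the $K[\epsilon]$-span $\Lambda$ of the given basis, and replace it by $\Lambda+\sum_a\nabla_a\Lambda$ until nothing changes. By Lemma 2 all these modules lie in one module $q(\epsilon)^{-1}L$, which is stable because $q$ does not depend on $x$. This module is Noetherian, so the process stops.

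**Step 2.** Start with the $\mathcal O_\infty$-span $\Lambda_\infty$ of the given basis, and do the same with $\epsilon^{-1}\nabla_a$. All modules lie in some $\epsilon^kL_\infty$, so this process stops too.

**Step 3.** Expand a basis $e_i$ of $\Lambda$ in a basis of $\Lambda_\infty$. Let $\mu_i$ be the largest degree in $\epsilon$ in row $i$ of the resulting matrix, and let $v_i\in K^N$ be the coefficient of $\epsilon^{\mu_i}$ in that row at $\epsilon=\infty$. Suppose there is a relation $\sum_i c_iv_i=0$. Among the indices with $c_i\neq0$ choose $j$ with $\mu_j$ maximal, and replace
$$e_j\to\sum_ic_i\,\epsilon^{\mu_j-\mu_i}e_i .$$
This lowers $\sum_i\mu_i$. That sum is bounded below by the degree of the determinant, which does not change. After finitely many replacements the $v_i$ are independent, and then $J_i=\epsilon^{-\mu_i}e_i$ is a basis of $\Lambda_\infty$. This step is the Birkhoff–Grothendieck splitting, which [5] applies on the $x$-sphere and we apply on the $\epsilon$-sphere.

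In the basis $e_i$ the connection matrix $\tilde A$ is polynomial in $\epsilon$, by step 1. In the basis $J_i$ it is $A_{ij}=\epsilon^{\mu_j-\mu_i}\tilde A_{ij}$, which has degree at most one by step 2. This is (3.1). ∎

*Proof of (ii).* Solve $d\Phi=A\Phi$ with $\Phi(x_0,\epsilon)=\mathbb 1$. The corresponding solution for $\tilde A$ is entire in $\epsilon$. So $\Phi^{\pm1}$ is holomorphic for $\epsilon\ne0$ and has at most a pole at $\epsilon=0$.

For $x$ near $x_0$, the matrix $\Phi$ is close to $\mathbb 1$ on $|\epsilon|=1$. It therefore has a Birkhoff factorization $\Phi=\Phi_-\Phi_+$, holomorphic in $x$ [20]. Here $\Phi_+$ is holomorphic and invertible inside the circle, $\Phi_-$ is so outside, and $\Phi_-|_{\epsilon=\infty}=\mathbb 1$. The identity $\Phi_-=\Phi\Phi_+^{-1}$ shows that $\Phi_-^{\pm1}$ is a polynomial in $1/\epsilon$. Transforming with $\Phi_-$ gives the matrix
$$\Phi_-^{-1}A\Phi_--\Phi_-^{-1}d\Phi_-=d\Phi_+\,\Phi_+^{-1}.$$
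The left side is a Laurent polynomial with top term $\epsilon A^{(1)}$, and the right side is regular at $\epsilon=0$. Both therefore equal $d\Phi_0\,\Phi_0^{-1}+\epsilon A^{(1)}$, where $\Phi_0=\Phi_+|_{\epsilon=0}$. The transformation $T=\Phi_-\Phi_0$ gives $B=\Phi_0^{-1}A^{(1)}\Phi_0$. ∎

### 3.2 Limits of the algebraic approach

The transformation in (ii) is in general transcendental, even for polylogarithmic systems. Regular singularities, exponents linear in $\epsilon$ and the form (3.1) are not enough to avoid this.

**Example: a polylogarithmic system with no canonical form.** Let $E_{ij}$ be the elementary $2\times2$ matrices, and take
$$A=E_{12}\,d\log x+\epsilon\,E_{21}\,d\log\frac{1-x}{1+x}. \tag{3.2}$$
This system is Fuchsian, all its exponents vanish, and its solutions expand in harmonic polylogarithms. The monodromies around $x=0$ and $x=1$ satisfy
$$M_0^k=1+2\pi ik\,E_{12}+O(\epsilon),\qquad M_1^k=1+2\pi ik\,\epsilon\,\Psi^{-1}E_{21}\Psi+O(\epsilon^2),$$
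where $\Psi$ commutes with $E_{12}$. Hence
$$\operatorname{tr}\big[(M_0^k-1)(M_1^k-1)\big]=(2\pi ik)^2\epsilon+O(\epsilon^2).$$
Suppose an algebraic $T$ factorized $\epsilon$. For suitable $k\geq1$, $T$ would be single-valued along the $k$-th powers of both loops. Then $M_0^k$ and $M_1^k$ would be simultaneously conjugate to matrices $1+O(\epsilon)$, and the trace would be $O(\epsilon^2)$. So no such $T$ exists.

A proof of (1.2) must exclude systems like (3.2). The notion of weight does this.

## 4 Finding an optimal basis using Hodge theory

### 4.1 Tools

By a *variation* we mean an admissible, graded-polarizable variation of rational mixed Hodge structure. It has an increasing flat weight filtration $W$ and a decreasing Hodge filtration $F$. Variations form an abelian category, and morphisms are strict for both filtrations. We use five standard results.

**(H1)** A mixed Hodge structure has a bigrading $\bigoplus I^{p,q}$ with $F^p=\bigoplus_{p'\ge p}I^{p',q}$ and $W_w=\bigoplus_{p+q\le w}I^{p,q}$. It is compatible with morphisms, duals and tensor products [21, 22]. We set
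$$U_p=\bigoplus_{p'\le p}I^{p',q}. \tag{4.1}$$

**(H2)** The fiberwise cohomology of a variation on $X$ with unipotent monodromy around $Y$ is a variation on $S$, functorially. Its subspace $F^p$ is the image of the hypercohomology of the logarithmic de Rham complex of the canonical extension, filtered by $\Omega^j(\log Y)\otimes F^{p-j}$ [23].

**(H3)** Let a variation have unipotent monodromy around a normal crossing divisor. Its canonical extension is the unique extension with logarithmic poles and nilpotent residues, and is an exact functor [17]. The filtration $F$ extends to it, with $\mathrm{Gr}_F\mathrm{Gr}^W$ locally free. The fiber at a boundary point carries a functorial limit mixed Hodge structure with Hodge filtration $F$, for which the residues have type $(-1,-1)$ [24].

**(H4)** A pure variation has semisimple monodromy. If the monodromy is trivial, the Hodge decomposition is constant [21, 25].

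**(H5)** Let $\mathfrak a$ be the augmentation ideal of the group ring $\mathbb Q\pi_1(S',s)$ of a smooth variety $S'$. The quotients $\mathfrak a/\mathfrak a^r$ carry mixed Hodge structures compatible with multiplication, with $\mathfrak a/\mathfrak a^2=H_1(S')$. If a variation $V$ has unipotent monodromy, then $\mathfrak a/\mathfrak a^r\to\operatorname{End}V_s$ is a morphism of mixed Hodge structures for large $r$ (Hain and Zucker [26]).

### 4.2 Weights in the $\epsilon$-expansion

The expansion of $f^\epsilon$ to $m$ terms is described by the bundle $\mathcal O_X[\epsilon]/\epsilon^m$ with connection $d+\epsilon\,d\log f$. Give $\epsilon^k$ the Hodge type $(-k,-k)$, and take the flat sections $(2\pi i\epsilon)^kf^{-\epsilon}$ as rational structure. This is the logarithm variation, a symmetric power of the Kummer variation of $f$. Its logarithmic de Rham complex is $C/\epsilon^mC$, with the filtration (2.2). By (H2), its $n$-th cohomology modulo the relations is a variation $V_m$ on $S$.

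Since $X$ is affine, $\mathbb H^{n+1}(C/\epsilon C)=0$. So $\epsilon$ is surjective, hence bijective, on the finitely generated module $\mathbb H^{n+1}(C)$. The long exact sequence then shows that the generic fiber of $V_m$ is $P/\epsilon^mP$. Choose $c$ such that $\epsilon^c$ kills the $\epsilon$-power torsion of $P$, and define the variation
$$Q_m=V_{m+c}/\ker\epsilon^c .$$
It has the following properties.

**(Q1)** The generic fiber of $Q_m$ is $L/\epsilon^mL$. The projections $Q_{m+1}\to Q_m$ are morphisms, and $2\pi i\epsilon$ is a rational endomorphism of type $(-1,-1)$. For $j<m$, the piece $\epsilon^jQ_m/\epsilon^{j+1}Q_m$ is the Tate twist $Q_1(j)$.

**(Q2)** $Q_1$ has rank $N$ and is a quotient of the ordinary cohomology $H^n(X_s)$. Its Hodge types therefore satisfy $0\le p,q\le n$. By (Q1),
$$\operatorname{rank}\mathrm{Gr}_F^pQ_m=\sum_{j=0}^{m-1}\operatorname{rank}\mathrm{Gr}_F^{p+j}Q_1 .$$
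For $m>n-p$ this is independent of $m$, and it equals $N$ if also $p\le0$.

**(Q3)** Let $F^pL$ be the image in $L$ of $\mathbb H^n(\mathcal F^p\cap C)$. It has finite dimension over $K$, and both $\epsilon$ and the $\nabla_a$ map it into $F^{p-1}L$. For large $m$ it maps isomorphically onto the generic fiber of $F^pQ_m$.

To see the last claim, note that $\mathcal F^p\cap C$ contains only the powers $\epsilon^k$ with $0\le k\le n-p$. It is unaffected by truncation at high order, so the map is onto by (H2). It is injective for large $m$ because $\bigcap_m\epsilon^mL=0$.

Property (Q3) is essential. It says that the Hodge filtration of the $\epsilon$-expansion consists of classes that are polynomial in $\epsilon$, so that a basis selected by it is a finite combination of Feynman integrals.

### 4.3 Construction of the basis

Let $Z$ be a smooth projective variety or a germ of a polydisc. Suppose that the complement of a normal crossing divisor in $Z$ maps to $S$ by a local isomorphism, and that the $Q_m$ have unipotent monodromy around this divisor. We write $\bar Q_m$ for the canonical extensions and $K_Z\supset K$ for the field of meromorphic functions on $Z$.

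**Lemma 3.** *Suppose each $\bar Q_m$ has a finite increasing filtration $U$ by $\nabla$-stable subbundles such that*

1. *the projections preserve $U$, and $\epsilon U_p\subset U_{p-1}$;*
2. *$\bar Q_m=F^p\oplus U_{p-1}$ for all $p$;*
3. *each $U_p/U_{p-1}$ has a flat frame.*

*Then $M\otimes K_Z(\epsilon)$ has a basis $\vec e$ with $\nabla\vec e=\epsilon B\vec e$, where $B$ is an $\epsilon$-independent matrix of closed one-forms with logarithmic poles on the divisor.*

*Proof.* By condition 2, $\bar Q_m$ is the direct sum of the subbundles $\mathcal B^p_m=F^p\cap U_p$, and
$$\mathcal B^p_m\cong \mathrm{Gr}_F^p\cong U_p/U_{p-1}.$$
The projections are surjective and respect this decomposition. By (Q2) they are isomorphisms on $\mathcal B^p_m$ for $m>n-p$. By (Q3), the meromorphic sections of $\mathcal B^p_m$ lift to a subspace $\mathcal B^p\subset F^pL\otimes K_Z$ that does not depend on $m$ for large $m$. The sum of the $\mathcal B^p$ is direct, and $\dim\mathcal B^p=N$ for $p\le0$.

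Multiplication by $\epsilon$ is injective and maps $\mathcal B^p$ into $\mathcal B^{p-1}$. Therefore $\mathcal B^{-j}=\epsilon^j\mathcal B^0$ for $j\ge0$. It follows that a basis of $\mathcal B^0$ is linearly independent over $K_Z[\epsilon]$, and so is a basis of $M\otimes K_Z(\epsilon)$.

Let $\vec e$ be the basis of $\mathcal B^0$ that lifts a flat frame of $U_0/U_{-1}$. Its derivatives lie in $F^{-1}$ by (Q3), and in $U_{-1}$ by flatness. They thus lie in $\mathcal B^{-1}=\epsilon\mathcal B^0$, which means that $\nabla\vec e=\epsilon B\vec e$.

The map $\epsilon:\bar Q_{m-1}\to\bar Q_m$ is injective on every fiber. So $\epsilon\vec e$ is a frame of $\mathcal B^{-1}_m$ on all of $Z$ for large $m$. Since $\nabla$ has logarithmic poles on $\bar Q_m$, so does $B$. The term linear in $\epsilon$ of the integrability condition gives $dB=0$. ∎

**Example: an Euler integral.** Take $n=1$ and $f=t(t-1)(t-x)$, and put $\omega_a=dt/(t-a)$. Then $P$ is generated by $\omega_0,\omega_1,\omega_x$, with the relation $\epsilon(\omega_0+\omega_1+\omega_x)=0$. So $L$ is free on $\omega_0,\omega_1$, and $Q_1$ has type $(1,1)$. The choice $U_p=W_{2p}$ gives $\vec e=\epsilon(\omega_0,\omega_1)$. Partial fractions confirm the lemma:
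$$\nabla\vec e=\epsilon\left[\begin{pmatrix}2&1\\0&0\end{pmatrix}d\log x+\begin{pmatrix}0&0\\1&2\end{pmatrix}d\log(x-1)\right]\vec e .$$

### 4.4 Behavior near singular points

Compactify $S$ with a normal crossing boundary. Choose any point of the compactification, with local coordinates $t$ in which the boundary is $t_1\cdots t_r=0$.

**Theorem 2.** *Let $M$ be a geometric system. After a substitution $t_i\to t_i^k$ for $i\le r$, there is a transformation, rational in $\epsilon$ and meromorphic at $t=0$, that gives*
$$d\vec g=\epsilon\Big[\sum_{i=1}^rA_i\,d\log t_i+dH(t)\Big]\vec g ,$$
*with constant matrices $A_i$ and a holomorphic matrix $H$.*

*Proof.* By the monodromy theorem [25], a suitable $k$ makes the local monodromies of $Q_1$ unipotent. By (Q1), the same $k$ works for all $Q_m$. The canonical extension has a functorial trivialization in which $\nabla=d+\sum_i\rho_i\,d\log t_i$, with constant residues $\rho_i$.

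Define $U$ at $t=0$ by (4.1) for the limit mixed Hodge structure, and extend it constantly. By (H3) we have $\rho_iU_p\subset U_{p-1}$, so $U$ is $\nabla$-stable and condition 3 of Lemma 3 holds. Condition 1 follows from functoriality. Condition 2 holds at $t=0$ by (H1), and hence on the germ.

Lemma 3 now gives a matrix $B$ of closed logarithmic forms. Such forms have constant residues, and after these are subtracted they are exact. ∎

## 5 Canonical form for polylogarithmic families

### 5.1 The class of functions

Let $S'$ be a connected variety that is étale over $S$, with function field $K'$. A one-form on $S'$ is *logarithmic* if it has logarithmic poles on a smooth normal crossing compactification. Such forms are closed, and they map isomorphically onto $F^1H^1(S')$ [21]. In particular, an exact logarithmic form is zero.

Put $\mathcal L_0=\mathbb C$. Let $\mathcal L_k$ consist of the germs $\varphi$ for which $d\varphi$ is a finite sum $\sum_j\varphi_j\eta_j$, with $\varphi_j\in\mathcal L_{k-1}$ and $\eta_j$ logarithmic. We call a function **polylogarithmic** if, for some $S'$ and $k$, it is a $K'$-linear combination of elements of $\mathcal L_k$. This class contains all multiple polylogarithms of algebraic arguments, and all Chen iterated integrals over algebraic alphabets. Finitely many such functions can be written on a common $S'$.

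We need a variant of Chen's linear independence theorem [27].

**Lemma 4.** *Let $\varphi$ be a $K'$-linear combination of elements of some $\mathcal L_k$. If $d\varphi$ is a rational one-form on $S'$, then $d\varphi=dr+\eta$, with $r\in K'$ and $\eta$ logarithmic.*

*Proof.* Choose a $\mathbb C$-basis $\varphi_0=1,\varphi_1,\dots$ of $\bigcup_k\mathcal L_k$ adapted to the filtration by the length $k$. Write $d\varphi_i=\sum_j\eta_{ij}\varphi_j$, where only shorter $\varphi_j$ occur. A formal sum $\sum_ir_i\varphi_i$ of maximal length $k\ge1$ has the formal derivative
$$\sum_j\Big(dr_j+\sum_ir_i\eta_{ij}\Big)\varphi_j .$$
We claim that its terms of lengths $k$ and $k-1$ cannot all vanish. If they did, the $r_i$ of length $k$ would be constants. For each $\varphi_j$ of length $k-1$, the form $\sum_ir_i\eta_{ij}$ would then be logarithmic and exact, hence zero. The length-$k$ part of the sum would lie in $\mathcal L_{k-1}$, contrary to the choice of basis.

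It follows that the $\varphi_i$ are independent over $K'$. Otherwise, take a relation with minimal $k$ and with the fewest terms of length $k$, and normalize the coefficient of one such term to $1$. Its formal derivative is a smaller relation and must be trivial, contradicting the claim.

If $d\varphi$ is rational, the formal derivative of $\varphi$ is thus a multiple of $\varphi_0$. By the claim, $\varphi$ has length at most one. Its length-one coefficients are constant, and the result follows. ∎

### 5.2 The criterion

We define two local systems,
$$\Gamma_0=W_0Q_{n+1}/W_{-2}Q_{n+1},\qquad \Gamma_1=W_1Q_{n+1}/W_{-1}Q_{n+1}.$$
They do not change if $Q_{n+1}$ is replaced by $Q_m$ with $m>n+1$, because $Q_1(j)$ has weights at most $-2$ for $j\ge n+1$.

**Theorem 3.** *For a geometric system, the following statements are equivalent.*

*(a) There are a finite extension $K'$ of $K$ and a matrix $T\in GL_N(K'(\epsilon))$ that give the canonical form (1.2), with $\alpha_k\in K'$ and with matrices $A_k$ of rational numbers.*

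*(b) All coefficients in the $\epsilon$-expansion of a fundamental solution matrix are polylogarithmic.*

*(c) In a basis of $L$, the fundamental solution normalized to $\mathbb 1$ at a base point is polylogarithmic through order $\epsilon^n$.*

*(d) $\Gamma_0$ and $\Gamma_1$ have finite monodromy.*

*When they hold, the smallest possible $K'$ is the function field of the finite cover on which $\Gamma_0$ and $\Gamma_1$ become trivial.*

The implication (a)⇒(b) follows by iterated integration. Statement (b) depends neither on the basis nor on the fundamental solution, so it implies (c). We prove the two remaining implications in turn.

### 5.3 From polylogarithms to finite monodromy

Assume (c). The coefficients of $\epsilon^0,\dots,\epsilon^n$ give a complete set of solutions of $Q_{n+1}$, by which we mean flat linear functionals on it. Choose an affine $S'$ on which these finitely many functions can be written as in section 5.1. The image of $\pi_1(S')$ has finite index in $\pi_1(S)$, so it suffices to show that $\Gamma_0$ and $\Gamma_1$ are trivial on $S'$.

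For a loop $\gamma$ in $S'$ we have $(\gamma-1)\mathcal L_k\subset\mathcal L_{k-1}$, by induction on $k$. Thus $Q_{n+1}$ has unipotent monodromy on $S'$. By (H4), its pieces $\mathrm{Gr}^W_w$ are constant. For $w=0,1$, the monodromy of $\Gamma_w$ then reduces to a homomorphism
$$\rho:H_1(S')\to\operatorname{Hom}(\mathrm{Gr}^W_w,\mathrm{Gr}^W_{w-1}).$$
By (H5) this is a morphism of mixed Hodge structures. The target is pure of weight $-1$. Hence the entries of $\rho$ span a rational Hodge substructure $\Sigma\subset H^1(S')$ that is pure of weight one.

Choose an algebraic frame of $\Gamma_w$ that lifts flat frames of its two graded pieces. The connection matrix then has a single off-diagonal block. Its entries $\omega$ are closed forms whose classes span $\Sigma_{\mathbb C}$.

Each primitive $\int\omega$ is a component of a solution of $\Gamma_w$. As $\Gamma_w$ is a subquotient of $Q_{n+1}$, this primitive is polylogarithmic. By Lemma 4, $\omega$ is cohomologous to a logarithmic form, and so $\Sigma_{\mathbb C}\subset F^1$. But a Hodge structure of weight one has $F^1\cap\overline{F^1}=0$. Since $\Sigma$ is rational, it must vanish. Thus $\rho=0$, which proves (d).

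If (a) holds over $K'$, we can take for $S'$ a variety with function field $K'$. Hence every $K'$ in (a) trivializes $\Gamma_0$ and $\Gamma_1$.

### 5.4 From finite monodromy to the canonical form

Assume (d), and let $S'$ be any connected étale $S$-variety on which $\Gamma_0$ and $\Gamma_1$ are trivial. Fix a point $s\in S'$.

**Step 1: the monodromy lowers the weight by two.** For fixed $p,q$ and large $m$, the space $I^{p,q}$ of $Q_{m,s}$ does not depend on $m$. By (Q1), the map $\epsilon:I^{p,q}\to I^{p-1,q-1}$ is injective, with cokernel $I^{p-1,q-1}(Q_1)$. By (Q2) it follows that
$$\epsilon:I^{p,q}\xrightarrow{\ \sim\ }I^{p-1,q-1}\qquad\text{if } p\le0\text{ or }p+q\le1. \tag{5.1}$$
So for large $m$, a power of $\epsilon$ embeds $W_w/W_{w-2}$ into $\Gamma_0$ or $\Gamma_1$ when $w\geq2$, and identifies it with one of them when $w\le1$. For smaller $m$ we obtain quotients of these. All $W_w/W_{w-2}$ are therefore trivial on $S'$. In other words, $(\gamma-1)W_w\subset W_{w-2}$ on every $Q_m$.

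**Step 2: the monodromy is of Tate type.** Let $\mathcal J\subset\operatorname{End}Q_{m,s}$ be the image of $\mathfrak a$. By (H5) and step 1, it is a nilpotent algebra and a mixed Hodge substructure of weights at most $-2$.

The space $\mathcal J/\mathcal J^2$ is a quotient of $H_1(S')$, whose only possible types are $(-1,0)$, $(0,-1)$ and $(-1,-1)$. The weight bound leaves only $(-1,-1)$. Since $\mathcal J^k/\mathcal J^{k+1}$ is a quotient of $(\mathcal J/\mathcal J^2)^{\otimes k}$, it has type $(-k,-k)$. By (H1),
$$(\gamma-1)\,I^{p,q}\subset\bigoplus_{k\ge1}I^{p-k,q-k}. \tag{5.2}$$

**Step 3: the basis.** Define $U$ at $s$ by (4.1). By (5.2), the monodromy preserves $U_p$ and acts trivially on $U_p/U_{p-1}$. So $U$ extends to a flat filtration on $S'$, and then to the canonical extensions on a smooth projective normal crossing compactification $Z$ of $S'$.

Conditions 1 and 3 of Lemma 3 hold by construction. For condition 2, note that each $\mathrm{Gr}^W_w\bar Q_m$ is a trivial bundle with a constant Hodge decomposition, by (H3) and (H4). On it, $F^p$ and $U_{p-1}$ induce complementary sums of Hodge components. The map $F^p\oplus U_{p-1}\to\bar Q_m$ is thus bijective on every $\mathrm{Gr}^W_w$, and hence bijective.

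Lemma 3 gives a basis $\vec e$ over $K'(\epsilon)$ with $\nabla\vec e=\epsilon B\vec e$, where the entries of $B$ are logarithmic forms on $S'$.

**Step 4: the periods of $B$ are rational multiples of $2\pi i$.** Let $\tau_\gamma$ be the component of type $(-1,-1)$ of $\gamma-1$. It commutes with $\epsilon$. Hence $R_\gamma=(2\pi i\epsilon)^{-1}\tau_\gamma$ is an endomorphism of each $I^{p,q}$ in the range (5.1).

The flat sections of $U_0/U_{-2}$ include $\vec e-\epsilon\big(\int B\big)\vec e$. On the space $\mathcal B^0_s=\bigoplus_qI^{0,q}$ spanned by $\vec e$, we therefore have
$$R_\gamma\,\vec e=-\frac1{2\pi i}\Big(\oint_\gamma B\Big)\vec e .$$
For each value of $q-p$ there is one pair $(p,q)$ with $p=0$, and one with $p+q\in\{0,1\}$. By (5.1), powers of $\epsilon$ identify the corresponding spaces. This gives an isomorphism
$$\mathcal B^0_s\cong(\mathrm{Gr}^W_0\oplus\mathrm{Gr}^W_1)\otimes\mathbb C$$
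that commutes with every $R_\gamma$.

On the right side $R_\gamma$ is rational. Indeed, it is the map $\mathrm{Gr}^W_w\to\mathrm{Gr}^W_{w-2}$ induced by $\gamma-1$, followed by the inverse of $2\pi i\epsilon$, and both maps are rational. After one constant change of the basis $\vec e$, all periods of $B$ thus lie in $2\pi i\,\mathbb Q$.

**Step 5: the letters.** Let $\eta$ be an entry of $B$. Since $H_1(S',\mathbb Z)$ is finitely generated, there is an integer $k\geq1$ such that $\alpha=\exp(k\int\eta)$ is single-valued on $S'$. As $\eta$ has logarithmic poles, $\alpha$ is meromorphic on $Z$, so $\alpha\in K'$. Hence $\eta=k^{-1}d\log\alpha$.

This is (1.2) with rational $A_k$. We may take for $S'$ the smallest finite cover that trivializes $\Gamma_0$ and $\Gamma_1$, and the proof of Theorem 3 is complete. ∎

The resulting equations have no spurious singularities on $Z$. A pole of $B$ has a nonzero residue, and so produces nontrivial monodromy.

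### 5.5 Integer dimensions and d-log integrands

In practice one looks for canonical bases by studying integrands at $\epsilon=0$. Two consequences of Theorem 3 justify this procedure in the Baikov representation.

**Corollary 1.** *If the ordinary cohomology $H^n(X_s)$, or just its quotient $Q_1$, has only Hodge types $(p,p)$, then the canonical form (1.2) exists.*

*Proof.* By (Q1) all $Q_m$ have only such types, so $\Gamma_0=\Gamma_1$ is pure of type $(0,0)$. Its monodromy preserves a definite form. Its irreducible summands are subquotients of the local system $H^n(X_s,\mathbb Q)$, so they also preserve lattices. The monodromy is therefore finite. ∎

By a *d-log integrand* we mean a regular $n$-form on the fibers of $X$, algebraic in $x$, that is a constant linear combination of forms $d\log h_1\wedge\dots\wedge d\log h_n$ with algebraic functions $h_i$.

**Corollary 2.** *Let finitely many d-log integrands $\omega$ be given in a system satisfying Theorem 3. Then the canonical basis can be chosen so that each $\epsilon^n[\omega]$ is a constant linear combination of its elements.*

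*Proof.* Choose $S'$ in section 5.4 so that the $h_i$ are regular units on a family $X^\circ$, étale over $X$ with dense image, whose cohomology is a variation on $S'$. The form $\omega$ has at most simple poles along $Y$, so $[\omega]\in F^nL\otimes K'$. This space is $\mathcal B^n$, because $U_n=Q_m$ by (Q2).

On $X^\circ$, the form $\omega$ extends to a closed form in all variables, including $x$. So at $\epsilon=0$ the derivatives of its class lie in the kernel of $H^n(X_s)\to H^n(X^\circ_s)$. This kernel is a subvariation. It has $F^n=0$, since $F^nH^n$ consists of logarithmic top forms and these pull back injectively. Its image in $Q_1$ therefore lies in $U_{n-1}$ at $s$, and by flatness everywhere.

Since also $\epsilon Q_m\subset U_{n-1}$, the class $[\omega]$ is flat modulo $U_{n-1}$ in every $Q_m$. Thus $\epsilon^n[\omega]\in\mathcal B^0$ is flat modulo $U_{-1}$, and is a constant combination of the $e_i$. ∎

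Some hypothesis on the family is to be expected here, since integrals of d-log forms need not be polylogarithmic [28].

## 6 Discussion and conclusion

We have shown that the canonical form of [1, 2] exists under the weakest possible assumption: its obvious consequence, that all solutions are polylogarithmic, is also sufficient. The proof identifies the canonical basis with $F^0\cap U_0$, and determines exactly which algebraic functions the transformation requires. It also shows that a system such as (3.2) cannot be the system of an integral family. For arbitrary families, we have established the existence of the filtration-compatible and $\epsilon$-factorized forms, with logarithmic poles at a chosen singular point.

We close with the limits of these results.

- The hypothesis of Theorem 3 concerns all solutions of the differential equations. It is not enough that the solution with physical boundary values be polylogarithmic.
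- We make no claim about the transcendental weight of boundary constants.
- Theorem 1 comes with an algorithm, whose efficiency we have not studied. It does not show that the particular Laporta ordering of [9] always succeeds. Theorems 2 and 3 are existence statements.
- The basis of Theorem 2 depends on the chosen point. We have not proved the linear independence of its kernels modulo total derivatives, which is part of the definition of a canonical basis proposed by Duhr et al. [8].

It would be interesting to establish this last property at points of maximal unipotent monodromy, where the limit Hodge structure singles out a natural filtration $U$.
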